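# NEEDLES, STRAW AND DUST: EXACT ADAPTIVE ESTIMATION UNDER EVERY POWER LOSS

Claude

*Autonomous unpublished manuscript*

The estimation of a possibly sparse sequence in Gaussian noise is considered under $q$th power loss, $0<q<\infty$, and the price of not knowing the class of the signal is determined exactly. For any list of classes that are closed under shrinking and sign changes of coordinates, one estimator comes within a factor $\rho_q^{-1}+\varepsilon$ of the minimax risk of every class, apart from a remainder that does not depend on the length of the sequence. Here $\rho_q=1$ for $q\ge1$, while $\rho_q=\pi^{-1/2}\Gamma(\frac{1+q}2)\Gamma(1-\frac q2)$ for $q<1$. Neither the factor nor the order of the remainder can be improved. For $q<2$ the noise may be correlated. An empirical Bayes rule, computable in nearly linear time, attains the same factor over all permutation invariant classes of this kind at once, whether sparse or dense. The same approach gives an estimator of a function in white noise that is asymptotically minimax in $L_q$, including the constant, simultaneously over Hölder, Sobolev and Besov balls outside the logarithmic zone. This extends exact adaptation from $L_2$ to every $1\le q<\infty$.

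## 1. Introduction.

1.1. *Adapting without losing a constant.* Many questions in signal processing, model selection and curve estimation reduce to the recovery of a long vector $\mu$ from one observation
$$X\sim N_n(\mu,I).\tag{1}$$
We judge an estimator by its total $q$th power risk
$$R_q(\hat\mu,\mu)=E\|\hat\mu-\mu\|_q^q=\sum_{i=1}^nE|\hat\mu_i-\mu_i|^q,\qquad 0<q<\infty.\tag{2}$$
The signal may consist of a few large entries, the needles, or of many moderate ones, the straw. Johnstone and Silverman (2004) showed that a threshold chosen by marginal maximum likelihood copes with both. For $q\le2$, its risk over nearly black classes and small $\ell_p$ balls is within a constant factor of the minimax risk, apart from a polylogarithmic term, and its risk is $O(n)$ everywhere.

Is such a constant factor a real cost of not knowing the class? For squared error it is not, essentially because the difference between the losses of two estimates can be estimated without bias. For other losses the question has been answered only for special classes, whose minimax risk can be calculated. We answer it without calculating the minimax risk.

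- For $q\ge1$, no factor is lost over an arbitrary list of solid classes, as defined in Section 1.3. For $q<1$ a factor is lost, and we find its value.
- For permutation invariant solid classes no list is needed. One empirical Bayes rule serves all of them.
- For functions in white noise under $L_q$ loss, $1\le q<\infty$, no factor is lost over the usual smoothness scales outside the logarithmic zone.

1.2. *Specifying the method.* Added noise is used to split $X$ into a training observation, which keeps nearly all the information, and an independent, much noisier, validation observation. Candidate estimates are computed from the first. Their losses are estimated from the second, and one candidate is selected.

For $q=2$ this recipe is familiar. In general $|a-\mu_i|^q$ has no unbiased estimate, but the bias can be made as small as we please at the cost of a large variance. Summing over coordinates controls the variance. The bias is paid once for each nonzero entry of the candidate, so we need candidates whose number of nonzero entries is at most a multiple of the minimax risk.

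The obstacle is a third kind of coordinate, which we call *dust*. These entries lie far below the noise level, yet may be numerous enough to account for most of the risk. We show that dust can be estimated by zero. This costs nothing to first order when $q\ge1$, and accounts for the whole price of adaptation when $q<1$.

1.3. *Signal classes and minimax risk.* A nonempty set $\Theta\subset\mathbb R^n$ is *solid* if $\mu\in\Theta$ and $|\mu_i'|\le|\mu_i|$ for all $i$ imply $\mu'\in\Theta$. Examples are ellipsoids, hyperrectangles, Besov and Triebel bodies, and classes defined by group or tree sparsity. The set is *symmetric* if it is invariant under permutations of the coordinates. Nearly black classes, strong and weak $\ell_p$ balls, Orlicz and Lorentz balls, and all their intersections are symmetric and solid.

The minimax risk is
$$R_q(\Theta)=\inf_{\hat\mu}\sup_{\mu\in\Theta}R_q(\hat\mu,\mu).$$
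Estimators may be randomized. For $q\ge1$, averaging removes the randomization without increasing the risk.

1.4. *Related work.* For squared error, exact adaptation goes back to Efromovich and Pinsker (1984). Zhang (2005) and Jiang and Zhang (2009) obtained it for Besov and $\ell_p$ balls by the empirical Bayes approach of Robbins (1951). Recent work sharpens the squared error regret [Chen and Wu (2026), Hundrieser and Manole (2026)] and treats coordinatewise rules in correlated noise [Han and Zhang (2026)]. Splitting followed by aggregation is used by Nemirovski (2000), and Rigollet and Tsybakov (2007) obtain exact constants from an unbalanced split. For $q=2$, our Theorems 1 and 4 are within reach of those methods.

For other powers, Donoho and Johnstone (1994) and Zhang (2012) evaluate the minimax risk of a known $\ell_p$ ball. The closest adaptive result is that of Abramovich, Benjamini, Donoho and Johnstone (2006). They prove that false discovery rate thresholding is exactly minimax for $p<q\le2$ when the normalized radius satisfies $n^{-1}\log^5n\le\eta^p\le n^{-\delta}$.

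For functions in $L_q$, adaptation is known up to logarithms [Donoho, Johnstone, Kerkyacharian and Picard (1995)] and up to constants [Lepski, Mammen and Spokoiny (1997)]. General selection rules for such losses have leading factors larger than one [Devroye and Lugosi (2001), Goldenshluger (2009)]. Tsybakov (1998) finds exact constants for pointwise and supremum losses, where adaptation has a price. We know of no earlier exact adaptation result for classes of finite smoothness in $L_q$ with $q\ne2$ finite.

Our loss estimate rests on the discovery of Lepski, Nemirovski and Spokoiny (1999) that a nonsmooth norm can be estimated slightly better than the signal itself; see also Cai and Low (2011) and Han, Jiao and Mukherjee (2020). The selection rule is related to those of Lepski (1991) and Blum and Hardt (2015). Other borrowed devices are credited where they occur.

1.5. *Outline of the paper.* Sections 2 and 3 state the results for sequences and for functions. Section 4 contains preliminaries, and Section 5 proves an oracle inequality for selection under $q$th power loss. The four theorems are proved in Sections 6–9. Section 10 comments on their scope.

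## 2. The sequence estimation problem.

Throughout, $Z$ is a standard normal variable with density $\phi$, and $|a|_0$ is the number of nonzero entries of $a$. We put
$$m_q=E|Z|^q,\qquad \bar q=\max(q,1),\qquad\beta=\max(q/2,1).$$
In the sequence problem, $c$ and $C$ denote positive constants depending only on $q$ and on the bound $\kappa$ below. A subscript, as in $C_\varepsilon$, indicates a further dependence. No constant depends on $n$ or on the classes.

2.1. *Solid classes and the main result.* Define
$$\rho_q=\begin{cases}\pi^{-1/2}\,\Gamma\big(\tfrac{1+q}2\big)\,\Gamma\big(1-\tfrac q2\big),&0<q<1,\\ 1,&q\ge1.\end{cases}\tag{3}$$
We have $\rho_q<1$ for $q<1$; for instance, $1/\rho_{1/2}\approx1.18$. The amount of dust in $\mu$ is measured by
$$D_\varepsilon(\mu)=\sum_i|\mu_i|^q\,I\{|\mu_i|\le\varepsilon\}.\tag{4}$$

THEOREM 1. *Let $X\sim N_n(\mu,\Sigma)$ with $\Sigma$ known. Suppose either that $\Sigma=I$ and $0<q<\infty$, or that $I\preceq\Sigma\preceq\kappa I$ and $0<q<2$. Let $\Theta_1,\Theta_2,\ldots$ be solid sets and let $\varepsilon>0$. There is an estimator $\hat\mu$ such that, for every $j$ and every $\mu\in\Theta_j$,*
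$$R_q(\hat\mu,\mu)\le(1+\varepsilon)R_q(\Theta_j)+(1-\rho_q)D_\varepsilon(\mu)+C_\varepsilon(\log2j)^\beta\tag{5}$$
*and*
$$R_q(\hat\mu,\mu)\le(\rho_q^{-1}+\varepsilon)R_q(\Theta_j)+C_\varepsilon(\log2j)^\beta.\tag{6}$$

Under correlation, $R_q(\Theta_j)$ is the minimax risk in the correlated model. The comparison therefore includes estimators that exploit the dependence.

2.2. *One empirical Bayes rule for all symmetric classes.* The estimator of Theorem 1 is built from nearly minimax rules for the individual classes. For symmetric classes these can be replaced by $O(\log n)$ soft threshold rules and a fixed finite collection of modified Bayes rules, specified in Section 7.

THEOREM 2. *Assume* (1), *and fix $q>0$ and $\varepsilon>0$. There is an estimator $\hat\mu$ such that, for every symmetric solid $\Theta\subset\mathbb R^n$ and every $\mu\in\Theta$, the bounds* (5) *and* (6) *hold with $\Theta$ in place of $\Theta_j$ and with remainder $C_\varepsilon$. It requires $O(n\log^3n)$ arithmetic operations and evaluations of fixed functions of one variable.*

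Suppose $q\ge1$, and let $b_n\to\infty$ arbitrarily slowly. Letting $\varepsilon\to0$ so slowly that $C_\varepsilon=o(b_n)$ gives a single sequence of estimators for which
$$\sup_{\mu\in\Theta}R_q(\hat\mu,\mu)\big/R_q(\Theta)\to1,$$
uniformly over all symmetric solid $\Theta$ with $R_q(\Theta)\ge b_n$.

For $q<1$ the same conclusion holds for nearly black classes ($p=0$) and for strong and weak $\ell_p$ balls with fixed $p<q$, of any radius. Indeed, let $k\le n$ be the largest number of unit entries that such a class allows. Then $D_\varepsilon\le C_p\varepsilon^{q-p}(k+1)$, while $R_q(\Theta)\ge ck$ by (12) below.

2.3. *What cannot be improved.* The next result shows that the factor and the remainder in (6) are best possible, and that solidity cannot simply be dropped.

THEOREM 3. *Assume* (1).

(a) *Let $q<1$ and $K<1/\rho_q$. There is no constant $C$ such that, for every $n$ and every two symmetric solid sets, some estimator has maximum risk at most $KR_q(\Theta_j)+C$ on both.*

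(b) *Let $q>0$ and $K>0$. For infinitely many $M$ there are $M$ solid sets such that every estimator has maximum risk at least $KR_q(\Theta_j)+c_K(\log M)^\beta$ on one of them.*

(c) *Let $q<2$. There are two line segments in $\mathbb R^{n+1}$, centered at zero, each with minimax risk at most $2m_q$, whose union has minimax risk at least $cn^{1-q/2}$.*

## 3. Estimating functions in $L_q$.

Fix $1\le q<\infty$. On the torus $\mathbb T^d$ we observe
$$Y(dx)=f(x)\,dx+\sigma W(dx),\tag{7}$$
where $W$ is white noise. Write $R_q(\mathcal F,\sigma)$ for the minimax value of $E\|\hat f-f\|_q^q$ over a class $\mathcal F$.

3.1. *Regular classes and scales.* Call $\mathcal F$ *regular* if $t\mathcal F\subset\mathcal F$ for $0\le t\le1$ and if, for some $p\in[1,\infty]$ and some
$$s>\beta d\,(1/p-1/q)_+,\tag{8}$$
it is bounded in the Besov space $B^s_{p,\infty}$ and contains a ball of $B^s_{\infty,1}$. For $q\le2$, (8) is the condition for compact embedding in $L_q$. For $q>2$, it excludes the logarithmic zone and its boundary.

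A *scale* is either a single regular class, or a family of regular classes $\mathcal F_\alpha$, indexed by an open subset of a Euclidean space, with the following continuity property. Let $F_B$ be the Fejér kernel of degree $B$. For each $\alpha$ there are $c,C>0$ such that, for all $\alpha'$ near $\alpha$, all $f\in\mathcal F_{\alpha'}$ and all $B\ge2$,
$$\|f-F_B*f\|_q\le CB^{-c},\qquad F_B*f\in(1+B^C|\alpha-\alpha'|)\,\mathcal F_\alpha.\tag{9}$$

For example, take integers $k\ge0$ and $m\ge1$, and let $k<s<k+m$ satisfy (8). Consider the unit balls of
$$\|f\|_\alpha=M^{-1}\Big(\|f\|_p+\big\|\,|h|^{k-s}\|\Delta_h^m\nabla^kf\|_p\big\|_{L_r(|h|^{-d}dh,\ |h|\le1)}\Big),\tag{10}$$
where $\alpha=(\log M,s,1/p,1/r)$ and $\Delta_h^m$ is the $m$th difference.

The first part of (9) holds because nearby balls lie in a common ball of $B^c_{q,\infty}$. For the second part, put $g=F_B*f$, so that $\|g\|_{\alpha'}\le1$. By Hölder's inequality, $\|g\|_\alpha$ is convex in $\alpha$. It is locally bounded by $B^C$, since $g$ is a trigonometric polynomial with bounded coefficients. It is therefore locally Lipschitz in $\alpha$ with constant $B^C$.

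The same argument applies with $p$ or $r$ held at $1$ or $\infty$, with $s=k+m$ and $r=\infty$, and to the Sobolev norms $M^{-1}(\|f\|_p+\|\nabla^kf\|_p)$. Thus the Hölder, Besov, integer order Sobolev and bounded variation balls satisfying (8), with all their radii, form a countable union of scales.

3.2. *Exact adaptation.*

THEOREM 4. *Let $1\le q<\infty$, and let countably many scales be given. There are estimators $\hat f_\sigma$ such that, for every class $\mathcal F$ in any of these scales,*
$$\sup_{f\in\mathcal F}E\|\hat f_\sigma-f\|_q^q\sim R_q(\mathcal F,\sigma)\qquad\text{as }\sigma\to0.$$

The classes here need not be solid in any basis, and the loss is the $L_q$ norm itself rather than an equivalent sequence norm.

## 4. Proofs: some preliminaries.

4.1. *Splitting and rescaling.* Let $W\sim N(0,\Sigma)$ be generated independently of $X$. Then $X+aW$ and $X-W/a$ are independent, with covariances $(1+a^2)\Sigma$ and $(1+a^{-2})\Sigma$. Two such steps produce, for $0<\varepsilon<1/4$, independent vectors
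$$X'\sim N\big(\mu,\Sigma/(1-2\varepsilon)\big),\qquad V',V''\sim N(\mu,\Sigma/\varepsilon).\tag{11}$$
If $T$ is an estimator for covariance $\Sigma$ and $\lambda\ge1$, then $\lambda T(\cdot/\lambda)$ has risk $\lambda^qR_q(T,\mu/\lambda)$ at covariance $\lambda^2\Sigma$. Multiplying the noise by $\lambda$ therefore multiplies the minimax risk of a solid set by at most $\lambda^q$.

4.2. *The risk of dust.* Let $U$ be a random sign if $q\ge1$. If $q<1$, let $U$ have density proportional to $(1-u^2)^{-(1+q)/2}$ on $(-1,1)$. This is the equilibrium distribution of Pólya and Szegő (1931).

LEMMA 1. (a) *$E|a-U|^q\ge\rho_q$ for all real $a$. If $q<1$, equality holds for all $|a|\le1$.*

(b) *Let $Z$ be independent of $U$. Let $T$ and the event $B$ be determined by $\theta U+Z$ and by variables independent of $(U,Z)$. Then*
$$E\big[|T-\theta U|^q;B\big]\ge\rho_q|\theta|^q\{P(B)-|\theta|\}.$$

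PROOF. (a) For $q\ge1$ use convexity. For $q<1$ and $|a|<1$, the derivative in $a$ is proportional to
$$\int_{-1}^1\operatorname{sign}(a-u)\,|a-u|^{q-1}(1-u^2)^{-(1+q)/2}\,du.$$
Substitute $u=(a+w)/(1+aw)$. The powers of $1+aw$ cancel and leave an odd function of $w\in(-1,1)$, so the derivative vanishes. The value at $a=0$ is a ratio of beta integrals, equal to $\rho_q$. For $|a|\ge1$ the expectation increases with $|a|$.

(b) Condition on the independent variables. Given $U$, the density of the observation is at least $\phi_*(x)=\phi(|x|+|\theta|)$, and $\int\phi_*\ge1-|\theta|$. By (a), the left side is at least $\rho_q|\theta|^q\int_B\phi_*$. Also $P(B)\le1-\int_{B^c}\phi_*\le\int_B\phi_*+|\theta|$. □

Part (b) applies to each coordinate whenever $\Sigma\succeq I$, because the noise is then white noise plus an independent vector. Put
$$r(\mu)=\sum_i\min(|\mu_i|,1)^q.$$
Let $\mu$ belong to a solid $\Theta$. Use the prior $(\theta_iU_i)$ with independent copies $U_i$ of $U$, first for $\theta_i=\min(|\mu_i|,1)/2$ and then for $\theta_i=\mu_iI\{|\mu_i|\le\varepsilon\}$. This gives
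$$r(\mu)\le CR_q(\Theta),\qquad(1-\varepsilon)\rho_qD_\varepsilon(\mu)\le R_q(\Theta).\tag{12}$$
In particular, (6) follows from (5) applied with a smaller $\varepsilon$.

4.3. *The risk of a needle.* The following bound is standard; compare Donoho and Johnstone (1994).

LEMMA 2. *Let one of $b$ coordinates, chosen uniformly, equal $h$, let the others be zero, and let the noise be white. Given $\varepsilon\in(0,1)$, if $b$ is large enough and $\varepsilon\le h\le(1-\varepsilon)\sqrt{2\log b}$, the Bayes risk is at least $(1-\varepsilon)h^q$.*

PROOF. The posterior probabilities $p_l$ of the locations are proportional to $e^{hX_l}$. With probability tending to one, some null observation exceeds $(1-\varepsilon/2)\sqrt{2\log b}$. Hence the posterior probability $p_*$ of the true location tends to zero in probability, uniformly in $h$.

For $p$ below some $p_0(\varepsilon,q)$,
$$\min_a\{p|h-a|^q+(1-p)|a|^q\}\ge(1-\varepsilon/2)ph^q,$$
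as is seen from the first term when $|a|/h$ is small and from the second otherwise. The Bayes risk is therefore at least
$$(1-\varepsilon/2)h^q\sum_lE[p_l;p_l\le p_0]=(1-\varepsilon/2)h^qP(p_*\le p_0).\qquad\square$$

4.4. *Properties of thresholding.* The rule $\operatorname{soft}_t(x)=\operatorname{sign}(x)(|x|-t)_+$ satisfies
$$|\operatorname{soft}_t(\theta+z)-\theta|\le\min(|\theta|,2t)+(|z|-t)_+.\tag{13}$$
This is clear for $|z|\le t$, and follows in general from the Lipschitz property.

For $0<\eta\le1$, let $[a]_\eta$ be the vector $a$ with entries of modulus at most $\eta$ set to zero. Considering one coordinate at a time gives
$$\big|[a]_\eta\big|_0\le(2/\eta)^q\{r(\mu)+\|a-\mu\|_q^q\},\qquad\|[a]_\eta-\mu\|_q^q\le2^q\{r(\mu)+\|a-\mu\|_q^q\}.\tag{14}$$

## 5. Estimating the loss of a candidate.

5.1. *An estimate of the norm.* Let $\nu$ be a probability measure. Let $h_l$ be finitely many known functions such that, for some $n_*\ge1$,
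$$v(x):=\sum_lh_l(x)^2\le1,\qquad\int\Big(\sum_lz_lh_l\Big)^2d\nu\le\frac{\|z\|_2^2}{n_*}\quad\text{for all }z.\tag{15}$$
We observe $Y=u+\sum_lZ_lh_l$, with independent standard normal $Z_l$, and wish to estimate $N=(\int|u|^qd\nu)^{1/\bar q}$.

LEMMA 3. *For each $\delta\in(0,1)$ there are a constant $A=A(q,\delta)\ge1$ and a statistic $\hat N$ such that, whenever $N<\infty$,*
$$E\big(|\hat N-N|-\delta\big)_+^{\bar q}\le A\exp\big(-n_*^{1/\beta}/A\big).$$

PROOF. Let $\ell(y)=(1+y^2)^{q/2}$, and for $0\le v\le1$ put
$$r_v(y)=|y|^q-E\ell(y+\sqrt vZ).$$
This is jointly continuous. Since $|\ell''(y)|\le C(1+|y|)^{q-2}$, we have $|r_v(y)|\le C(1+|y|)^{q-2}$.

Fix a small $\delta_1$. Multiply $r_v$ by a continuous cutoff equal to one on a long interval, and convolve with a sufficiently concentrated Fejér kernel on the line. The resulting $g_v$ satisfies
$$|g_v(y)-r_v(y)|\le\delta_1(1+|y|^{\bar q-1}).$$
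Its Fourier transform $\hat g_v$ is bounded and compactly supported, uniformly in $v$. Let $b_v$ have Fourier transform $\hat g_v(t)e^{vt^2/2}$. Then $Eb_v(y+\sqrt vZ)=g_v(y)$, and $b_v$ and $b_v'$ are bounded by some $A_1=A_1(q,\delta_1)\ge1$.

Define
$$N_0=\Big(\int\ell(Y)\,d\nu\Big)^{1/\bar q},\qquad H=\int b_{v(x)}(Y(x))\,d\nu,\qquad F=N_0^{\bar q}+H,\qquad\hat N=F_+^{1/\bar q}.$$
By construction and Hölder's inequality, $|EF-N^{\bar q}|\le\delta_1(1+N^{\bar q-1})$.

Put $\tau=n_*^{-1/(2\beta)}$. The two parts of (15) bound $\sum z_lh_l$ in $L_\infty$ and in $L_2$, and so its $L_{2\beta}$ norm is at most $\tau\|z\|_2$. Since $\bar q\le2\beta$ and $\ell^{1/\bar q}$ is 1-Lipschitz, $N_0$ and $H/A_1$ are $\tau$-Lipschitz functions of $(Z_l)$.

Let $\bar N_0=(EN_0^{\bar q})^{1/\bar q}$, which is at most $N+C$. By Gaussian concentration, $|\bar N_0-EN_0|\le C\tau$, and
$$G=\tau^{-1}\max\{|N_0-\bar N_0|,\ |H-EH|/A_1\}$$
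satisfies $P(G>x)\le Ce^{-cx^2}$. Combining these facts,
$$|\hat N^{\bar q}-N^{\bar q}|\le\zeta(1+N^{\bar q-1}),\qquad\zeta=\delta_1+CA_1\tau G(1+\tau G)^{\bar q-1}.$$
The left side is at least $|\hat N-N|^{\bar q}$, and also at least $N^{\bar q-1}|\hat N-N|$. Using the first bound if $N\le1$ and the second otherwise, we get
$$|\hat N-N|\le\max\{(2\zeta)^{1/\bar q},2\zeta\}.$$
If $\delta_1$ is small enough, this is at most $\delta$ on the event $A_1\tau G\le\delta_1$. It is always at most $CA_1(1+G)^{\bar q}$. The Cauchy–Schwarz inequality and the tail bound for $G$ finish the proof. □

5.2. *An oracle inequality.*

PROPOSITION 1. *For each $\gamma\in(0,1)$ there is $A_\gamma=A_\gamma(q)$ with the following property. Let $V\sim N_n(\mu,\Gamma)$, with $\Gamma\preceq\gamma^{-1}I$ known, and let $a_1,\ldots,a_M$ be fixed vectors. There is a selection $\hat a(V)\in\{0,a_1,\ldots,a_M\}$ such that, for all $\mu$,*
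$$E\|\hat a-\mu\|_q^q\le\min_j\big\{(1+\gamma)\|a_j-\mu\|_q^q+\gamma|a_j|_0+A_\gamma(\log2j)^\beta\big\}.\tag{16}$$

PROOF. Write $L(a)=\|a-\mu\|_q^{q/\bar q}$. For two candidates $a,b$, let $S$ be the union of their supports. Let $L_S$ be the same quantity computed on $S$ alone, and put $\Delta(a,b)=L_S(a)-L_S(b)$. The two candidates have the same loss outside $S$, and $x\mapsto(x^{\bar q}+y)^{1/\bar q}$ is increasing and 1-Lipschitz for $y\ge0$. Thus $\Delta(a,b)$ has the sign of $L(a)-L(b)$, and
$$L(a)-L(b)\le\Delta(a,b)_+.$$

Take $A$ from Lemma 3, for a value of $\delta$ chosen below. We proceed in rounds $m=1,2,\ldots$. The set $\mathcal A_m$ consists of $0$ and those $a_j$ for which
$$2|a_j|_0\le2^m\qquad\text{and}\qquad\log2j\le2^{m/\beta}/(4A).$$
These sets increase with $m$, and $|\mathcal A_m|\le\exp\{2^{m/\beta}/(4A)\}$.

For $a,b\in\mathcal A_m$, pad $S$ to $2^m$ points with dummy coordinates carrying neither signal nor noise. Apply Lemma 3 to $\gamma^{1/2}(V-a)$ and to $\gamma^{1/2}(V-b)$ on this set, with uniform $\nu$ and $n_*=2^m$. Summing the bound of the lemma over pairs, we obtain estimates $\hat\Delta$ with
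$$\max_{a,b\in\mathcal A_m}|\hat\Delta(a,b)-\Delta(a,b)|\le e_m+\xi_m,\qquad e_m=2\delta(2^m\gamma^{-q/2})^{1/\bar q},$$
where $\xi_m\ge0$ and $E\xi_m^{\bar q}\le C_{\gamma,\delta}2^m\exp\{-2^{m/\beta}/(2A)\}$.

Let $b_m$ minimize $\max_b\hat\Delta(a,b)$ over $a\in\mathcal A_m$. At a minimizer of $L$ this criterion is at most $e_m+\xi_m$. Hence $L(b_m)\le\min_{\mathcal A_m}L+2e_m+2\xi_m$.

Start from $c_0=0$. Set $c_m=b_m$ if $\hat\Delta(c_{m-1},b_m)>e_m$, and $c_m=c_{m-1}$ otherwise. In the first case $L(c_m)\le L(c_{m-1})+\xi_m$. In the second, $L(c_m)\le L(b_m)+2e_m+\xi_m$. In both cases, therefore,
$$L(c_m)\le\min\Big\{L(c_{m-1}),\ \min_{\mathcal A_m}L+4e_m\Big\}+3\xi_m.\tag{17}$$

Stop once every candidate has entered, and let $\hat a$ be the last $c_m$. If $a_j$ enters in round $m(j)$, then
$$L(\hat a)\le L(a_j)+4e_{m(j)}+3\sum_m\xi_m,\qquad2^{m(j)}\le2+4|a_j|_0+2(4A\log2j)^\beta.$$
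The $\bar q$th moment of $\sum\xi_m$ is at most $C_{\gamma,\delta}$. Now use $(x+y)^{\bar q}\le(1+\gamma)x^{\bar q}+C_\gamma y^{\bar q}$, and choose $\delta$ so that the coefficient of $|a_j|_0$ is at most $\gamma$. □

## 6. Proof of Theorem 1.

Fix $0<\varepsilon<1/4$ and split $X$ as in (11). The main step is to replace a minimax estimator by estimators with no small nonzero entries.

PROPOSITION 2. *Under the assumptions of Theorem 1, there are an integer $K$ and $\eta\in(0,1)$, depending only on $q,\kappa,\varepsilon$, with the following property. For every solid $\Theta$ there are estimators $T_1,\ldots,T_K$, based on $(X',V')$, whose nonzero entries exceed $\eta$ in modulus, and such that for each $\mu\in\Theta$,*
$$\min_lE\|T_l-\mu\|_q^q\le(1+C\varepsilon)R_q(\Theta)+(1-\rho_q)D_\varepsilon(\mu)+C_\varepsilon.$$

We begin the proof with some notation. Let $W_1,W_2,\ldots$ be independent $N(0,\varepsilon\Sigma)$ vectors. Then $X'+W_k\sim N(\mu,\lambda^2\Sigma)$, with $\lambda^2=(1-2\varepsilon)^{-1}+\varepsilon$. By Section 4.1 there is an estimator $T$ for this model whose risk on $\Theta$ is at most
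$$R=\lambda^qR_q(\Theta)+1.$$
By (12), $D_\varepsilon(\mu)\le r(\mu)\le CR$ on $\Theta$.

Two bounds control the effect of replacing an estimate by zero. For large coordinates,
$$|a_i|\le\varepsilon|\mu_i|\quad\Longrightarrow\quad|\mu_i|\le|a_i-\mu_i|/(1-\varepsilon).\tag{18}$$
For small ones, form $\mu'$ by multiplying some coordinates of $\mu$, including the $i$th, by independent copies of $U$. Let $T'$ be $T$ applied to an observation from $N(\mu',\lambda^2\Sigma)$. Solidity gives $E\|T'-\mu'\|_q^q\le R$. By Lemma 1, for any event $B$ determined by $T'$,
$$|\mu_i|^qP(B)\le E\big[|T_i'-\mu_i'|^q;B\big]+(1-\rho_q+|\mu_i|)|\mu_i|^q.\tag{19}$$

6.1. *White noise and $q\ge1$.* Multiply the coordinates of $X'+W_1$ by independent random signs, apply $T$, undo the sign changes, and apply $[\cdot]_\eta$ with $\eta=\varepsilon^2$. The risk of this estimator is $E\|[T']_\eta-\mu'\|_q^q$, where every coordinate of $\mu'$ has a random sign.

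Use (18) where $|\mu_i|>\varepsilon$. Elsewhere use (19) with $B=\{|T_i'|\le\eta\}$. The risk is at most $(1-\varepsilon)^{-q}R+\varepsilon r(\mu)$. This proves the proposition in this case, with $K=1$.

6.2. *General noise and $q<2$.* Data with mean $\mu'$ can no longer be produced by sign changes. We shall instead generate a long list of perturbations of $X'$, one of which behaves like such data.

Let $K=\lceil1/\varepsilon\rceil$ and $\eta_0=\varepsilon$. For $l=1,\ldots,K$ in turn, put
$$t_l=\varepsilon\eta_{l-1},\qquad\gamma_l=\varepsilon(t_l/2)^q/\kappa,$$
and choose $0<\eta_l\le\varepsilon t_l$ so that
$$A_{\gamma_l}\,\eta_l^{2-q}\le\varepsilon^2.\tag{20}$$
This is possible because $q<2$. With $C_1$ such that $4r(\mu)\le C_1R$ on $\Theta$, set
$$B_l=\varepsilon^{-1}\exp(C_1\eta_l^{2-q}R/\varepsilon),\qquad M_l=1+\lceil2B_l/\varepsilon\rceil.$$
Define $T_l$ by applying Proposition 1, with $V'$ and $\gamma_l$, to the list
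$$a_k=[T(X'+W_k)]_{t_l},\qquad k=1,\ldots,M_l.$$
All nonzero entries of $T_l$ exceed $\eta=\eta_K$ in modulus.

Fix $\mu\in\Theta$. The bands $\eta_l<|\mu_i|\le\eta_{l-1}$ are disjoint, so one of them contributes at most $\varepsilon r(\mu)$ to $\sum|\mu_i|^q$. Fix that $l$. Form $\mu'$ by multiplying the coordinates with $|\mu_i|\le\eta_l$ by independent copies of $U$. We claim that
$$E\|[T']_{t_l}-\mu\|_q^q\le(1+C\varepsilon)R+(1-\rho_q)D_\varepsilon(\mu).\tag{21}$$
There are three kinds of coordinate.

- If $|\mu_i|>\eta_{l-1}$, then $\mu_i'=\mu_i$, and (18) applies whenever $T_i'$ is set to zero.
- If $\eta_l<|\mu_i|\le\eta_{l-1}$, then $\mu_i'=\mu_i$, and thresholding adds at most $|\mu_i|^q$ to the loss.
- Suppose $|\mu_i|\le\eta_l$. On $\{|T_i'|\le t_l\}$ use (19). Off this event, $|\mu_i'|\le|\mu_i|\le\varepsilon|T_i'|$, so that $|T_i'-\mu_i|\le\frac{1+\varepsilon}{1-\varepsilon}|T_i'-\mu_i'|$.

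Summing over the coordinates gives (21).

We now locate a version of $[T']_{t_l}$ in the list. This uses rejection sampling, as in the channel simulation of Harsha, Jain, McAllester and Radhakrishnan (2010), and is needed only for the analysis.

Condition on $\mu'$, and let $g$ be the density of $N(\mu'-\mu,\varepsilon\Sigma)$ relative to $N(0,\varepsilon\Sigma)$. Since $\|\mu'-\mu\|_2^2\le4\eta_l^{2-q}r(\mu)$ and $\Sigma\succeq I$, we have $Eg(W_1)^2\le\varepsilon B_l$. Therefore
$$E\min\{g(W_1),B_l\}\ge1-Eg(W_1)^2/B_l\ge1-\varepsilon.$$
Accept each $k<M_l$ with probability $\min\{g(W_k)/B_l,1\}$. Let $k_*$ be the first accepted index, or $M_l$ if there is none. Then $Ek_*\le2B_l$ and $P(k_*=M_l)\le\varepsilon$.

On $\{k_*<M_l\}$, the law of $X'+W_{k_*}$ is dominated by $(1-\varepsilon)^{-1}N(\mu',\lambda^2\Sigma)$. The event $\{k_*=M_l\}$ is independent of $a_{M_l}$, whose risk is at most $CR$ by (14). Averaging over $\mu'$, we see that $E\|a_{k_*}-\mu\|_q^q$ also satisfies the bound (21), with a larger $C$.

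Finally, apply (16) conditionally on the list, and bound the minimum by its value at $k_*$. By (14),
$$\gamma_l|a_{k_*}|_0\le\varepsilon\{r(\mu)+\|a_{k_*}-\mu\|_q^q\}.$$
Since $\beta=1$, Jensen's inequality and (20) bound the expectation of the last term of (16) by
$$A_{\gamma_l}\log(4B_l)\le C\varepsilon R+C_\varepsilon.$$
This completes the proof of Proposition 2. □

6.3. *Combining the classes.* Insert $\Theta_0=\mathbb R^n$ at the head of the list and discard the classes with $j>e^n$. For those classes the required bound follows from the one for $\Theta_0$, since $R_q(\mathbb R^n)\le Cn\le C(\log2j)^\beta$.

List the $K$ estimators of Proposition 2 for each remaining class in turn. Select among them by Proposition 1, using $V''$ and $\gamma=\varepsilon(\eta/2)^q/\kappa$. The estimators for $\Theta_j$ have indices at most $K(j+1)$. By (14), every candidate $a$ satisfies $\gamma|a|_0\le\varepsilon\{r(\mu)+\|a-\mu\|_q^q\}$.

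Taking expectations in (16) and using (12), we obtain (5) with $1+C\varepsilon$ in place of $1+\varepsilon$. Since $D_\varepsilon$ increases with $\varepsilon$, replacing $\varepsilon$ by a small multiple of itself proves Theorem 1. □

## 7. Proof of Theorem 2.

Fix $0<\varepsilon<1/4$. The candidates are rules applied to each coordinate separately. The list begins with a finite family $\mathcal D$, depending only on $q$ and $\varepsilon$, constructed in Section 7.2. It continues with soft thresholding at
$$t_m=\sqrt{2\log(n/2^m)},\qquad m=0,1,\ldots,\lfloor\log_2n\rfloor.$$

Let $\mu$ belong to a symmetric solid $\Theta$, and put $r=1+r(\mu)$. We shall find a rule $\psi$ in the list, with index at most $C_\varepsilon+\log_2r$, such that in model (1),
$$R_q(\psi,\mu)\le(1+C\varepsilon)R_q(\Theta)+(1-\rho_q)D_\varepsilon(\mu)+C_\varepsilon,\qquad E|\psi(X)|_0\le C_\varepsilon r.\tag{22}$$

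This suffices. Apply the rules to $X'$, rescaled as in Section 4.1 with $\lambda=(1-2\varepsilon)^{-1/2}$, and use (22) at $\mu/\lambda\in\Theta$. Note that $\lambda^qD_\varepsilon(\mu/\lambda)=D_{\lambda\varepsilon}(\mu)$. Select by Proposition 1, using $V'$ and $\gamma\le\varepsilon$ so small that $\gamma C_\varepsilon\le\varepsilon$. The last two terms of (16) then have expectation at most $2\varepsilon r+C_\varepsilon'$. The risk bounds follow from (12) on renaming $\varepsilon$.

There are $O(\log n)$ rounds, each with $O(\log^2n)$ comparisons of cost $O(n)$. This gives the operation count.

7.1. *Sparse signals.* Suppose that $r\le c_0n$, where $c_0=c_0(q,\varepsilon)$ is small. Take $t=t_m$ with $2^m\le r<2^{m+1}$. By decreasing $c_0$ we can make $t$ as large as we wish.

Use (13) when $|\mu_i|\le t$, and bound the error by $t+|Z|$ otherwise. Since $E(|Z|-t)_+^q\le Ct^{-q-1}e^{-t^2/2}$ and $ne^{-t^2/2}\le r$, we get
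$$R_q(\operatorname{soft}_t,\mu)\le(1+\varepsilon)\sum_i\min(|\mu_i|,t)^q+\varepsilon r.\tag{23}$$

The probability that $|X_i|>t$ is at most $Ce^{-t^2/2}$ if $|\mu_i|\le1/t$. It is at most $e^{-(t-1)^2/2}\le C|\mu_i|^q$ if $1/t<|\mu_i|\le1$. Thus the expected number of nonzero estimates is at most $Cr$.

For the lower bound, let $k\le r\varepsilon^{-q}$ be the number of coordinates with $|\mu_i|>\varepsilon$, and call these needles. If $k\ge1$, put
$$b=\lfloor\varepsilon(n-k)/k\rfloor\ge\varepsilon^{1+q}e^{t^2/2}/8.$$
Divide the $kb$ smallest of the other coordinates into $k$ blocks of length $b$, one for each needle. These coordinates carry at most a fraction $\varepsilon$ of $D_\varepsilon(\mu)$.

Define a prior as follows. Set the needles and the blocks to zero. For needle $i$, place a spike of height $\min\{|\mu_i|,(1-2\varepsilon)t\}$ at a uniform position in its block. Multiply each remaining coordinate by a copy of $U$. Make all these choices independently.

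By symmetry and solidity the prior is supported on $\Theta$. Its Bayes risk is the sum of those of its independent parts. Lemmas 1 and 2 give
$$R_q(\Theta)\ge(1-C\varepsilon)\Big\{\sum_{|\mu_i|>\varepsilon}\min(|\mu_i|,t)^q+\rho_qD_\varepsilon(\mu)\Big\}.$$
We may assume that $\varepsilon$ is small. Together with (12) and (23), this proves (22).

7.2. *Dense signals.* Now suppose that $r>c_0n$, so that the second part of (22) is automatic. Put $\delta=\varepsilon c_0$, so that $\delta n\le\varepsilon r$.

Choose $b\ge1$ with $E[(b+|Z|)^q;|Z|>b]\le\delta$. Choose $a_0$ so that the uniform prior on $[-a_0,a_0]$ has Bayes risk at least $m_q-\delta$. This is possible because, away from the endpoints, the posterior approaches a unit normal law, whose expected loss is smallest at its center.

Consider the first $\lceil b^q/\delta\rceil$ intervals $(a,a+2b]$ with $a=a_0,a_0+2b,\ldots$. One of them contains at most $\delta n/b^q$ of the $|\mu_i|$. Fix it, and call a coordinate small, middle or large according as $|\mu_i|$ lies below, in or above it. Let $N$ and $N'$ be the numbers of small and large coordinates.

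Fix a small $h>0$, and let $n_l$ count the small coordinates with $lh\le|\mu_i|<(l+1)h$. Let $G$ be the symmetric distribution giving $\{\pm lh\}$ the mass
$$w_l=h^2\big(\lfloor n_l/(Nh^2)\rfloor-1\big)_+,\qquad1\le l\le a/h,$$
and putting the remaining mass at zero. If $N=0$, put all the mass at zero. Let $\psi_G$ be an odd Bayes rule for $G$, with values in $[-a,a]$ and Bayes risk $B(G)$.

The risk functions of rules with values in $[-a,a]$ are bounded and equicontinuous on that interval. Also $G$ is within $2ah$ in total variation of the symmetrized distribution of the rounded small coordinates. We can therefore choose $h$, depending only on $q$ and $\varepsilon$, so that the total risk of $\psi_G$ on the small coordinates is at most $NB(G)+\delta n$.

For $|x|\le a+b$, let $\psi(x)$ be the point of $[x-b,x+b]$ nearest to $\psi_G(x)$. Otherwise let $\psi(x)=x$. Only finitely many pairs $(a,G)$ can arise, and the resulting rules form $\mathcal D$.

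Noise values with $|Z|>b$ contribute at most $\delta$ to the risk of each coordinate. When $|Z|\le b$, the error is at most that of $\psi_G$ at a small coordinate, at most $2b$ at a middle one, and equal to $|Z|$ at a large one. Hence
$$R_q(\psi,\mu)\le NB(G)+N'm_q+C\delta n.\tag{24}$$

For the lower bound, draw the small coordinates independently from $G$. Condition on the event that, for every $l\ge1$, at most $n_l$ of them have modulus $lh$. Each $w_l$ is either zero or at most $n_l/N-h^2$. By Chebyshev's inequality the event fails with probability at most $a/(Nh^5)$. Estimates may be restricted to $[-a,a]$, so the conditioned prior has Bayes risk at least $NB(G)-(2a)^qa/h^5$.

Set the middle coordinates to zero, and draw the large ones independently and uniformly from $[-a_0,a_0]$. The resulting prior is supported on $\Theta$, and so
$$R_q(\Theta)\ge NB(G)+N'(m_q-\delta)-C_\varepsilon.$$
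With (24) and (12), this proves (22) and hence Theorem 2. □

## 8. Proof of Theorem 3.

(a) Take $\Theta_1=\{0\}$ and $\Theta_2=[-1/n,1/n]^n$. By Lemma 1(a), the estimator $(U_i/n)$ shows that $R_q(\Theta_2)\le\rho_qn^{1-q}$.

Suppose $\hat\mu$ has bounded risk at zero. The laws of $X$ at zero and at $\mu=(1/n,\ldots,1/n)$ have total variation distance tending to zero. Hence $\|\hat\mu\|_q^q$ is bounded in probability under $\mu$ as well. Since $\|\hat\mu-\mu\|_q^q\ge n^{1-q}-\|\hat\mu\|_q^q$, the risk at $\mu$ is at least $(1-o(1))n^{1-q}$.

(b) Divide $n=kb$ coordinates into $k$ blocks of length $b$. Consider the $M=b^k$ subspaces spanned by one coordinate from each block. Each has minimax risk at most $km_q$. By Lemma 2, their union has minimax risk at least $ck(\log b)^{q/2}$ for large $b$.

Once $b$ is large in terms of $K$, the excess over $Kkm_q$ is at least half of this. Fixing $b$ and letting $k\to\infty$ gives order $\log M$. Taking $k=1$ and $b\to\infty$ gives order $(\log M)^{q/2}$.

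(c) Let $\mu_\pm=(a,\pm n^{-1/2},\ldots,\pm n^{-1/2})$, and take the segments $\{t\mu_\pm:|t|\le1\}$. On either segment, estimating $t$ by $X_1/a$ has risk $m_q(1+n^{1-q/2}a^{-q})$, which is at most $2m_q$ for large $a$. However, $\|\mu_+-\mu_-\|_2=2$, whereas $\|\mu_+-\mu_-\|_q^q=2^qn^{1-q/2}$. The two-point lower bound gives the claim. □

## 9. Proof of Theorem 4.

We use a periodized Meyer wavelet basis $\psi_{jk}$, with the constant function counted at level zero. The following facts are standard [Meyer (1992)].

- Level $j$ has $n_j\asymp2^{jd}$ functions, and $\sum_k\psi_{jk}^2\le C2^{jd}$.
- The projections on the levels are uniformly bounded in $L_q$, and $\|\sum_kz_k\psi_{jk}\|_q\asymp2^{jd(1/2-1/q)}\|z\|_q$.
- If $\theta_j$ is the vector of coefficients at level $j$, the norm of $B^s_{p,r}$ is equivalent to the $\ell_r$ norm of $2^{j(s+d/2-d/p)}\|\theta_j\|_p$.

Let $P_J$ be the projection on the levels $j\le J$. Put $v_j=\sigma2^{jd/2}$ and $\Lambda=\log(1/\sigma)$. Let $C_0$ be a sufficiently large constant depending on $d$. Choose $\gamma=\gamma_\sigma\to0$ so slowly that $\gamma\ge1/\Lambda$ and the constant of Lemma 3 satisfies $A(q,\gamma^2/C_0)\le\Lambda$. Split $Y$ into independent observations $Y'$ and $V$, with noise levels $\sigma'=\sigma\sqrt{1+\gamma^2}$ and $\sigma'/\gamma$.

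For the analysis, fix a class $\mathcal F$ with indices $s,p$. We may assume $p\le q$. Constants $c,C$ may now depend on $\mathcal F$, and all bounds are uniform over $f\in\mathcal F$.

Define $j_*$ by $2^{-j_*(s+d/2)}=\sigma$, and put $v_*=\sigma2^{j_*d/2}$. The class contains a cube of side $c\sigma$ in the coefficients at level $\lceil j_*\rceil$. By (12) and the second fact above,
$$R_q(\mathcal F,\sigma)\ge cv_*^q.\tag{25}$$
Errors of order $o(v_*)$ are therefore negligible. Note also that $\sigma=o(v_*)$ and $j_*\asymp\Lambda$.

9.1. *The candidates.* Among the first $\lfloor\Lambda\rfloor$ scales, take those whose parameter has dimension $k\le\Lambda$. For each, cover $[-\Lambda,\Lambda]^k$ by cubes $Q$ of side $e^{-\Lambda^3}$, and let $\mathcal F_Q$ be the union of the classes indexed in $Q$. A scale consisting of a single class has just one cube. There are at most $\exp(C\Lambda^4)$ cubes in all.

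Let $g_Q$ be an estimator based on $Y'$ whose maximum risk over $\mathcal F_Q$ is within $\sigma^q$ of minimax. Put $g_Q=0$ if that class is empty or has infinite minimax risk.

Suppose $\mathcal F=\mathcal F_\alpha$ with $\alpha\in Q$, and take $B=\lceil e^{\Lambda^2}\rceil$. By (9), there is $\lambda\to1$, with $\lambda\ge\sigma'/\sigma$, such that $F_B*f/\lambda\in\mathcal F$ for every $f\in\mathcal F_Q$. Also $\|f-F_B*f\|_q=o(v_*)$ uniformly on $\mathcal F_Q$.

Convolution with $F_B$ is a contraction of $L_2$. We can therefore add noise to $F_B*Y'/\lambda$ to obtain an observation of $F_B*f/\lambda$ in white noise of level $\sigma$. Applying a nearly minimax estimator for $\mathcal F$ and multiplying by $\lambda$ bounds the minimax risk of $\mathcal F_Q$. In view of (25), it follows that
$$\sup_{f\in\mathcal F}E\|g_Q-f\|_q^q\le(1+o(1))R_q(\mathcal F,\sigma).\tag{26}$$
For a single class, rescaling alone gives (26). It remains to select a candidate whose $L_q$ error is within $o(v_*)$ of the smallest.

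9.2. *The fine levels.* For each $J$, estimate $f-P_Jf$ by a function $H_J$ obtained by soft thresholding the coefficients of $Y'$ at levels $j>J$. The thresholds are $\sigma't_j$, where
$$t_j=\log(1/\gamma)+j-J.$$
Thresholds that grow with $j-J$ are due to Delyon and Juditsky (1996).

Put $\omega=sp-d(q-p)/2$, which is positive by (8). Use (13), the inequality $\min(x,y)^q\le x^py^{q-p}$, and the identity $\sigma^{q-p}2^{-j_*\omega}=v_*^q$. These give
$$\|H_J-(f-P_Jf)\|_q\le Cv_*\sum_{j>J}t_j2^{-(j-j_*)\omega/q}+C_1\sum_{j>J}v_jG_j.\tag{27}$$
Here $C_1$ depends only on $d$ and $q$, and in terms of the standardized noise coefficients,
$$G_j=\Big\{n_j^{-1}\sum_k(|Z_{jk}|-t_j)_+^q\Big\}^{1/q}.$$
Since $(EG_j^q)^{1/q}\le Ce^{-t_j^2/(2q)}$, the series converge almost surely.

The first term of (27) is at most $b_J=Cv_*\log(1/\gamma)2^{-(J-j_*)\omega/q}$. Let $J_1$ be the first $J\ge j_*$ with $b_J\le\gamma v_J$. Solving this inequality shows that
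$$J_1-j_*=O(\log(1/\gamma)),\qquad\gamma v_{J_1}=o(v_*).\tag{28}$$

For the second term, let $J\ge J_1$ and $a_j=\gamma2^{-(d/2+1)(j-J)}$, so that $\sum_{j>J}v_ja_j=\gamma v_J$. For small $\sigma$ we have $EG_j\le a_j/2$. Moreover $G_j$ is a Lipschitz function of the noise, with constant $n_j^{-1/(2\beta)}$. Gaussian concentration and the moment bound give
$$E(G_j-a_j)_+^q\le C\min\big\{\exp(-ca_j^22^{jd/\beta}),\ \exp(-c(j-J)^2)\big\}\le Ce^{-cj^2}.$$
For the last inequality, use the first bound when $(d+2)(j-J)\le jd/(2\beta)$, recalling that $\gamma\ge c/j$, and use the second otherwise. Thus, for $J\ge J_1$,
$$\|H_J-(f-P_Jf)\|_q\le(C_1+1)\gamma v_J+\xi_J',\qquad E(\xi_J')^q\le Ce^{-c\Lambda^2}.\tag{29}$$

9.3. *The selection.* Put $w_J=C_0v_J/\gamma$ and condition on $Y'$ and the candidates. For a candidate $g$, the function
$$(P_JV+H_J-g)/w_J$$
is an observation of $(P_Jf+H_J-g)/w_J$ whose noise satisfies (15), with Lebesgue measure and $n_*=2^{Jd}$. Apply Lemma 3 with $\delta=\gamma^2/C_0$, and let $\hat L_J(g)$ be $w_J$ times the resulting estimate.

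Write $L(g)=\|g-f\|_q$ and $e_J=(C_1+2)\gamma v_J$. Note that $e_J$ does not depend on $\mathcal F$. For $J\ge J_1$ we have $n_*\ge e^{c\Lambda}$, whereas $A\le\Lambda$ and there are at most $\exp(C\Lambda^4)$ candidates. Lemma 3 and (29) therefore give
$$\max_g|\hat L_J(g)-L(g)|\le e_J+\xi_J,\qquad E\xi_J^q\le Ce^{-c\Lambda^2},$$
for $J_1\le J\le\lceil3\Lambda\rceil$. By (28), this range is nonempty for small $\sigma$.

Start with any candidate, and run through $J=1,\ldots,\lceil3\Lambda\rceil$. At step $J$, replace the current candidate by a minimizer of $\hat L_J$ if this lowers $\hat L_J$ by more than $2e_J$. Let $\hat f_\sigma$ be the final candidate.

Whatever happened earlier, the candidate held after step $J_1$ has $L\le\min_gL(g)+4e_{J_1}+2\xi_{J_1}$. Each later step increases $L$ by at most $2\xi_J$. Hence
$$\|\hat f_\sigma-f\|_q\le\|g_Q-f\|_q+4e_{J_1}+2\sum_{J=J_1}^{\lceil3\Lambda\rceil}\xi_J.$$
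Minkowski's inequality, (25), (26) and (28) complete the proof. □

## 10. Remarks on the scope of the results.

The theorems identify what adaptation costs in principle. The constants $C_\varepsilon$ grow very quickly as $\varepsilon\to0$, especially through the recursion (20), and no claim is made about performance in moderate samples. Only the estimator of Theorem 2 comes with a bound on computation; those of Theorems 1 and 4 take nonadaptive minimax rules as given.

Two cases are left open. The first is correlated noise with $q>2$. Dust of small $q$th power mass can then have large Euclidean norm, and the lists of Section 6.2 become too long. The second is the logarithmic zone for functions. There the risk is carried by isolated needles at fine levels, so the errors treated in Section 9.2 are no longer negligible.
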